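\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Hb}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\oo}[1]{\overline{#1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Obstruction flatness implies real analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth, strongly pseudoconvex, obstruction flat hypersurface in $\C^n$, $n\geq2$, is locally CR equivalent to a real analytic one. The same holds if the logarithmic coefficient of the Bergman kernel vanishes on the hypersurface. Consequently, Ramadanov's conjecture and its strong form reduce to domains with real analytic boundary. We also show that compact obstruction flat CR manifolds of dimension at least five have finite dimensional local moduli. The main tool is an analyticity theorem for fully nonlinear subelliptic systems on contact manifolds.
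\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the regularity of obstruction flat hypersurfaces. Ebenfelt, Xiao and Xu \cite{EXX1,EXX2} constructed large families of such hypersurfaces as circle and sphere bundles over K\"ahler manifolds with constant Ricci eigenvalues. For their examples over domains, an explicit formula shows that the solution of Fefferman's equation continues real analytically across the hypersurface. We shall show that real analyticity is forced by obstruction flatness alone, in every dimension and without any assumption of symmetry, smallness or compactness.

We first recall the notions involved. Let $\Omega\subset\C^n$, $n\geq 2$, be a smoothly bounded strongly pseudoconvex domain. Cheng and Yau \cite{CY} solved the problem
\begin{equation}\label{MA}
J(u):=(-1)^n\det\begin{pmatrix}u&u_{\bar k}\\ u_j&u_{j\bar k}\end{pmatrix}=1\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
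\end{equation}
with $-\log u$ the potential of the complete K\"ahler--Einstein metric. Let $r$ be a Fefferman defining function, so that $J(r)=1+O(r^{n+1})$ \cite{Fe2}. By Lee and Melrose \cite{LM} and Fefferman \cite{Fe1}, the solution $u$ and the Bergman kernel $K$ on the diagonal have the form
\[
u\sim r\sum_{k\geq0}\eta_k\,(r^{n+1}\log r)^k,\qquad K=\frac{\phi}{r^{n+1}}+\psi\log r,\qquad \eta_k,\phi,\psi\in C^\infty(\oo\Omega).
\]
The boundary values $\cO=\eta_1|_{\partial\Omega}$ and $\psi_0=\psi|_{\partial\Omega}$ are local CR invariants, so they are defined on any strongly pseudoconvex CR manifold. One with $\cO\equiv0$ is called \emph{obstruction flat}. Graham \cite{Gr1} proved that $u$ is smooth up to an open piece of $\partial\Omega$ exactly when $\cO$ vanishes there.

Ramadanov's conjecture \cite{Ra} asserts that $\partial\Omega$ is spherical if $\psi$ vanishes to infinite order on $\partial\Omega$. It is known in $\C^2$ \cite{Gr2,BdM}, where $\psi_0$ is a nonzero multiple of $\cO$. The strong form asks for the same conclusion from $\cO\equiv0$. In $\C^2$, the strong form has been proved in the presence of an exact or approximate symmetry by Curry and Ebenfelt \cite{CE1,CE2}, and for ellipsoids by Gregorovi\v c, Kossovskiy, Li and Shi \cite{GKLS}. Rigidity near the ball is studied in \cite{HMM}. On the other hand, non-spherical real analytic solutions of $\cO=0$ abound locally \cite{Gr1,EXX3}, and compact ones exist in dimension at least five \cite{EXX1,EXX2}.

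The equation $\cO=0$ is not elliptic, and it is invariant under all smooth CR diffeomorphisms. In particular, it has non-analytic solutions which are CR equivalent to the sphere. The appropriate notion of analyticity is therefore the following one, studied by Kossovskiy and Zaitsev \cite{KZ}.

\begin{defn}
A smooth strongly pseudoconvex CR manifold is \emph{analytic} if every point has a neighborhood which is $C^\infty$ CR diffeomorphic to a real analytic hypersurface.
\end{defn}

Our first main result is the following.

\begin{thm}\label{main}
Let $\Sigma$ be a smooth strongly pseudoconvex hypersurface in a complex manifold of dimension $n\geq2$, or an abstract smooth strongly pseudoconvex CR manifold of dimension $2n-1\geq5$. If $\cO\equiv0$ on $\Sigma$, or if $\psi_0\equiv0$ on $\Sigma$, then $\Sigma$ is analytic.
\end{thm}

In the compact case, the solutions also come in finite dimensional families.

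\begin{thm}\label{moduli}
Let $(\Sigma,\mathsf J)$ be a compact, strongly pseudoconvex, obstruction flat CR manifold of dimension at least five. Then there are an integer $k$, a real analytic subset $S$ of a finite dimensional ball, and a real analytic family $(\mathsf J_y)_{y\in S}$ of obstruction flat CR structures on $\Sigma$ with the following property. Every smooth obstruction flat CR structure which has the same contact distribution as $\mathsf J$, and is sufficiently $C^k$-close to $\mathsf J$, is CR diffeomorphic to some $\mathsf J_y$. The same holds with $\psi_0$ in place of $\cO$.
\end{thm}

By Gray's theorem, fixing the contact distribution is no loss of generality. Theorem \ref{main} has the following consequences.

\begin{cor}\label{domains}
Let $\Omega\subset\C^n$, $n\geq2$, be a smoothly bounded strongly pseudoconvex domain with $\cO\equiv0$ or $\psi_0\equiv0$. Then there is a biholomorphism, extending to a diffeomorphism of the closures, from $\Omega$ onto a bounded domain $\Omega'\subset\C^n$ with real analytic boundary. If $\cO\equiv 0$, the Cheng--Yau solution of $\Omega'$ extends real analytically across $\partial\Omega'$.

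In particular, Ramadanov's conjecture, or its strong form, holds in $\C^n$ if it holds for domains with real analytic boundary.
\end{cor}

\begin{cor}\label{continuation}
\begin{itemize}
\item[(1)] Let $\Sigma$ be connected and satisfy the hypotheses of Theorem \ref{main}. If $\Sigma$ is spherical near one point, then it is spherical.
\item[(2)] Let $\Omega\subset\C^2$ be a smoothly bounded strongly pseudoconvex domain whose boundary is simply connected and obstruction flat. If some open subset of $\partial\Omega$ carries a nonzero infinitesimal CR automorphism, then $\Omega$ is biholomorphic to the ball.
\end{itemize}
\end{cor}

\begin{rmk}
We do not settle Ramadanov's conjecture or its strong form. Our results say that any counterexample is analytic and, for $n\geq3$, has finite dimensional local moduli. Part (2) of Corollary \ref{continuation} weakens the global symmetry assumed in \cite{CE1} to a symmetry near one point. For domains whose whole boundary is assumed to be real analytic, convergence of the Lee--Melrose expansion was studied by Han and Jiang \cite{HJ}.
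\end{rmk}

The analytic input is a general regularity theorem. Let $X_1,\dots,X_{2d}$ be the left invariant horizontal vector fields on the Heisenberg group $\Hb=\C^d\times\R$, and write $X^I=X_{i_1}\cdots X_{i_{|I|}}$. A system $\sum_{|I|=m}a_IX^I$ with constant, possibly rectangular, matrices $a_I$ is called \emph{Rockland} if it is injective on the smooth vectors of every nontrivial irreducible unitary representation of $\Hb$.

\begin{thm}\label{hypo}
Let $m\geq1$, and let $u$ be a vector valued function of class $C^{m+2d+4}$ near $x_0\in\Hb$ which solves a system
\begin{equation}\label{system}
F\bigl(x,(X^Iu)_{|I|\leq m}\bigr)=0
\end{equation}
with $F$ real analytic. Let $\sum_{|I|\leq m}a_I(x)X^I$ be the linearization of \eqref{system} at $u$. If $\sum_{|I|=m}a_I(x_0)X^I$ is Rockland, then $u$ is real analytic near $x_0$.
\end{thm}

By Darboux's theorem, this applies on every real analytic contact manifold. For linear equations, results of this kind are due to Treves \cite{Tr}, Tartakoff \cite{Ta} and M\'etivier \cite{Me}. Certain quasilinear sums of squares were treated by Tartakoff and Zanghirati \cite{TZ}. We have not found the fully nonlinear statement in the literature.

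We prove Theorem \ref{hypo} by the parameter trick known from elliptic and parabolic equations \cite{An,EPS}: one composes $u$ with compactly supported diffeomorphisms depending analytically on a parameter, and applies the implicit function theorem. The usual maps $x\mapsto x+\tau\chi(x)$ do not preserve the contact structure, and so cause a loss of derivatives. The flow of a general cut-off contact Hamiltonian preserves it, but is not analytic in time. The key observation is that both requirements are met if the cutoff is a function of a conserved quantity (Lemma \ref{flows}).

To deduce Theorem \ref{main} we fix a gauge, in the spirit of DeTurck and Kazdan \cite{DK}. Our gauge is the one of Cheng and Lee \cite{CL}, and we obtain it from the work of Bland and Duchamp \cite{BD}. This works for $n\geq3$. The case $n=2$ is reduced to $n=3$ by a ball bundle construction from \cite{EXX2}.

The paper is organized as follows. In \S\ref{prelim} we collect facts about the Heisenberg group and linearize $\cO$ and $\psi_0$. Theorem \ref{hypo} is proved in \S\ref{sechypo}, Theorems \ref{main} and \ref{moduli} in \S\ref{secmain}, and the corollaries in \S\ref{seccor}.

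\section{CR structures on the Heisenberg group}\label{prelim}

Put $d=n-1$. On $\Hb=\{(z,t)\}$ we use
\[
\theta=dt+i\sum(z_\alpha d\bar z_\alpha-\bar z_\alpha dz_\alpha),\qquad Z_\alpha=\partial_{z_\alpha}+i\bar z_\alpha\partial_t,\qquad T=\partial_t .
\]
Thus $[Z_\alpha,Z_{\bar\beta}]=-2i\delta_{\alpha\beta}T$, and the $X_j$ are the real and imaginary parts of the $Z_\alpha$. Repeated Greek indices are summed. We write $\cL=-\frac12(Z_\alpha Z_{\bar\alpha}+Z_{\bar\alpha}Z_\alpha)$, $\delta_r(z,t)=(rz,r^2t)$, and $B_r$ for the Heisenberg ball of radius $r$ about $0$. The order of a differential operator always counts horizontal derivatives, so that $T$ has order two.

The Folland--Stein space $\Gamma^s$ has the norm $\|v\|_s=\sum_{|I|\leq s}\|X^Iv\|_{L^2}$, and is defined similarly on compact contact manifolds. We shall use the following known facts.

\begin{itemize}
\item[(A)] \cite{FS,BD} The space $\Gamma^s$ is a Hilbert space, and is an algebra for $s\geq2d+4$. Moreover, $\Gamma^{s}\subset C^k$ when $s\geq 2k+2d+4$.
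\item[(B)] \cite{HN,DH} A left invariant homogeneous system $L_0$ of order $m$ is Rockland if and only if $\sum_{|I|=m}\|X^Iv\|_0\leq C\|L_0v\|_0$ for all $v\in C_c^\infty(\Hb)$. In particular, the Rockland condition is open. On a compact contact manifold, an operator with smooth coefficients whose frozen principal parts are Rockland has a left parametrix. It therefore has finite dimensional kernel and closed range as a map $\Gamma^s\to\Gamma^{s-m}$.
\item[(C)] \cite{BD} On a compact contact manifold and for large $s$, the contact diffeomorphisms of class $\Gamma^{s+1}$ form a smooth Hilbert submanifold $\mathcal D^{s+1}$ of the manifold of $\Gamma^{s+1}$ maps. Its tangent space at the identity consists of the contact vector fields with Hamiltonian in $\Gamma^{s+2}$.
\item[(D)] A CR diffeomorphism of class $C^k$, $k$ large, between smooth strongly pseudoconvex CR manifolds is smooth. It is real analytic if both manifolds are, and the same is true of infinitesimal automorphisms. Indeed, it lifts to a map preserving the absolute parallelisms of \cite{CM}.
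\end{itemize}
By (D), an analytic CR manifold has a unique compatible real analytic structure.

The nontrivial irreducible unitary representations of $\Hb$ are of two kinds. In a character, $T=0$, $Z_{\bar\alpha}=\zeta_\alpha$ and $Z_\alpha=-\bar\zeta_\alpha$, with $0\neq\zeta\in\C^d$. In the representation $\pi_\lambda$, $\lambda>0$, the smooth vectors are rapidly convergent series $\sum f_l$ of homogeneous polynomials $f_l$ of degree $l$ in $x\in\C^d$, and
\begin{equation}\label{fock}
T=i\lambda,\qquad Z_{\bar\alpha}=\sqrt{2\lambda}\,\partial_{x_\alpha},\qquad Z_\alpha=-\sqrt{2\lambda}\,x_\alpha,\qquad \cL f_l=\lambda(2l+d)f_l .
\end{equation}
For $\lambda<0$, the roles of $Z_\alpha$ and $Z_{\bar\alpha}$ are exchanged. In all these representations $\cL$ is injective. Hence
\begin{equation}\label{prolong}
X^Iw=0\ \text{ for all } |I|=j\quad\Longrightarrow\quad w=0 .
\end{equation}

A strongly pseudoconvex CR structure with contact distribution $\ker\theta$, and with positive Levi form with respect to $\theta$, is spanned by vector fields
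\[
W_{\bar\alpha}=Z_{\bar\alpha}+\varphi_{\alpha\beta}Z_\beta ,
\]
where the \emph{deformation tensor} $\varphi$ is a symmetric matrix of norm less than one. The integrability condition is
\[
N(\varphi)_{\alpha\beta\gamma}:=W_{\bar\alpha}\varphi_{\beta\gamma}-W_{\bar\beta}\varphi_{\alpha\gamma}=0 .
\]
If $\Psi$ is a contact diffeomorphism near the identity, $\Psi^*\varphi$ denotes the deformation tensor of the pulled back structure. It is a real analytic function of $\varphi\circ\Psi$ and the first horizontal derivatives of $\Psi$. For a complex function $f$, set
\[
(Df)_{\alpha\beta}=-\tfrac i2Z_{\bar\alpha}Z_{\bar\beta}f,\qquad D^*\varphi=\tfrac i2Z_\alpha Z_\beta\varphi_{\alpha\beta},\qquad A=D^*D,
\]
and let $\bar D,\bar D^*,\bar A$ be the conjugate operators. The contact vector field with real Hamiltonian $f$ is $fT+\frac i2(Z_{\bar\alpha}f)Z_\alpha-\frac i2(Z_\alpha f)Z_{\bar\alpha}$. Its flow changes the flat structure $\varphi=0$ with velocity $Df$.

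From now on, $\cI$ denotes either $\cO$ or $\psi_0$. Both are polynomial CR invariants of weight $n+1$ \cite{Fe3,Gr1,Gr2}. Thus, given a contact form, $\cI$ is a universal polynomial in the Tanaka--Webster curvature and torsion and their covariant derivatives, and it is multiplied by a positive factor when the contact form is changed. Writing this polynomial in the frame $W_{\bar\alpha}$, with contact form $\theta$, gives a left invariant expression $\cI(\varphi)$. It is polynomial in the derivatives of $\varphi,\bar\varphi$, has coefficients real analytic in $\varphi,\bar\varphi$, and is homogeneous of order $2n+2$ under dilations. We use the real part of the same expression to define $\cI(\varphi)$ for non-integrable $\varphi$.

The linearization of $\cI$ is known (cf.\ \cite{Gr2,HMM}). We include a derivation of the form we need.

\begin{lemma}\label{linear}
The linearization $\cI'$ of $\cI$ at $\varphi=0$ satisfies $\cI'(Df)=c\,P(\im f)$, where $c\neq0$ is a constant and
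\[
P=\prod_{j=0}^{n+1}\bigl(\cL+i(n+1-2j)T\bigr).
\]
\end{lemma}

\begin{proof}
For real $f$ the deformation $Df$ is trivial, so $\cI'(Df)=0$. Identify $\Hb$ with $\{\rho=0\}$, where $\rho=\im w-|z|^2$, by means of $E(z,t)=(z,t+i|z|^2)$. Given a real $v\in C_c^\infty(\Hb)$, Gray's theorem provides contact parametrizations $E_\epsilon$ of the hypersurfaces $\{\rho=\epsilon v\}$ with $E_0=E$. Write $\dot E=(fT+g_\beta Z_\beta)E$. Then $\im f=v$. Differentiating $W_{\bar\alpha}E_\epsilon=0$ in $\epsilon$ gives $g_\alpha=\frac i2Z_{\bar\alpha}f$ and $\dot\varphi=Df$. It therefore suffices to show that the first variation of $\cI$ along $\{\rho=\epsilon v\}$ is $cPv$.

In the coordinates $(z,t,\rho)$, the Laplacian of the metric with potential $-\log\rho$ is
\[
\Delta=\rho\bigl(\rho(\partial_\rho^2+T^2)-d\,\partial_\rho-\cL\bigr).
\]
Up to a constant factor, the linearization of $J$ at $\rho$ is
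\[
\Lambda U:=(\Delta-(n+1))(U/\rho)=\rho(\partial_\rho^2+T^2)U-(n+1)\partial_\rho U-\cL U .
\]
Write a formal power series $U$ as $e^{i\rho T}\sum Y_j\rho^j$. The coefficient of $\rho^j$ in $e^{-i\rho T}\Lambda U$ is
\begin{equation}\label{rec}
(j+1)(j-n-1)Y_{j+1}-\bigl(\cL+i(n+1-2j)T\bigr)Y_j .
\end{equation}
If \eqref{rec} vanishes for $j\leq n$, then for $j=n+1$ it is a nonzero multiple of $PY_0$. Now $\cO$ is a nonzero multiple of the boundary value of $(J(r)-1)/r^{n+1}$ \cite{Gr1}. Taking for $U$ the variation of the Fefferman defining function, which has $Y_0$ proportional to $v$, proves the lemma for $\cO$.

For $\psi_0$, use the Cayley transform to regard the deformation as one of the unit ball. By Hadamard's formula \cite{Ko}, the variation $(\log K)^{\textstyle\cdot}$ is a superposition of the functions $\bigl((1-|\cdot|^2)/|1-\langle\cdot,\zeta\rangle|^2\bigr)^{n+1}$, $|\zeta|=1$. These are annihilated by $\Delta-(n+1)$. Hence $U=\rho\,(\log K)^{\textstyle\cdot}$ solves $\Lambda U=0$. The expansion of $K$ depends smoothly on $\epsilon$ \cite{BS,GK}, and so $U=U_1+U_2\rho^{n+2}\log\rho$ with $U_1,U_2$ smooth. At $\rho=0$ we have $U_1=(n+1)v$, while $U_2$ is a nonzero multiple of $\dot\psi_0$. The coefficient of $\rho^{n+1}$ in $\Lambda U=0$, together with \eqref{rec}, shows that $U_2|_{\rho=0}$ is a nonzero multiple of $Pv$.
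\end{proof}

By \eqref{fock}, the operators $A$, $\bar A$ and $P$ act on the polynomials of degree $l$ in $\pi_\lambda$, $\lambda>0$, by the scalars
\begin{equation}\label{eigen}
A=\lambda^2l(l-1),\qquad \bar A=\lambda^2(l+d)(l+d+1),\qquad P=(2\lambda)^{n+2}\prod_{j=0}^{n+1}(l-1+j).
\end{equation}
In a character, $A=\bar A=|\zeta|^4/4$ and $P=|\zeta|^{2n+4}$.

\section{Proof of Theorem \ref{hypo}}\label{sechypo}

We begin with the flows that replace translations.

\begin{lemma}\label{flows}
For every $r>0$ there are $2d+1$ smooth flows $\Phi_\tau$ of contact diffeomorphisms of $\Hb$ with the following properties.
\begin{itemize}
\item[(1)] Each flow is the identity outside a compact subset of $B_r$.
\item[(2)] For every $k$, the map $\tau\mapsto\Phi_\tau-\id$ is real analytic near $\tau=0$ with values in $C^k(\Hb,\R^{2d+1})$.
\item[(3)] The generators of the flows are real analytic near $0$ and form a basis of $T_0\Hb$.
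\end{itemize}
\end{lemma}

\begin{proof}
We work first on the unit sphere $\mathbb S\subset\C^{d+1}$, with contact form $\theta_{\mathbb S}=\im\langle d\zeta,\zeta\rangle$. Fix a smooth function $\chi$ with $\chi(I)=0$ for $I\leq\frac12$ and $\chi(I)=I$ for $I\geq\frac34$, and put
\[
a=\chi+(1-I)\chi',\qquad b=\chi-I\chi' .
\]
Given a unit vector $e$, write $\zeta=\zeta_0e+\zeta'$ with $\zeta'\perp e$, let $I=|\zeta_0|^2$, and define
\[
R_\tau(\zeta)=e^{i\tau a(I)}\zeta_0\,e+e^{i\tau b(I)}\zeta' .
\]
These maps preserve $I$, so they form a flow. Since $a'=(1-I)\chi''$ and $b'=-I\chi''$,
\[
R_\tau^*\theta_{\mathbb S}=\theta_{\mathbb S}+\tau\bigl(I\,da+(1-I)\,db\bigr)=\theta_{\mathbb S}.
\]
The flow is the identity outside $K_e=\{I\geq\frac12\}$. On $\{I>\frac34\}$ we have $a=1$ and $b=0$, so its generator there is the linear vector field $i\langle\zeta,e\rangle e$.

Choose orthogonal points $p,q\in\mathbb S$. For $e$ near $p$, we have $q\notin K_e$ and $I(p)>\frac34$. As $e$ ranges over a neighborhood of $p$, the projections $\langle\cdot,e\rangle e$ span all Hermitian matrices. Hence the vectors $i\langle p,e\rangle e$ span $T_p\mathbb S$, and we select $2d+1$ vectors $e$ giving a basis.

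Transport the corresponding flows to $\Hb$ by a Cayley transform sending $p$ to $0$ and $q$ to infinity, followed by a small dilation. Then (1) and (3) hold. On the image of $K_e$, the transported flow has the form $\Phi_\tau(x)=H(x,\tau a(x),\tau b(x))$. Here $a,b$ are smooth functions of $x$, and $H$ is real analytic in all its variables. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem $\ref{hypo}$]
By a left translation, we may assume $x_0=0$. Put $s=m+2d+4$. Let $\Gamma^j_r$ denote the closure of $C_c^\infty(B_r)$ in $\Gamma^j$.

\smallskip
\textbf{Step 1.} \emph{The linearization is bounded below.}
Let $L$ be the linearization of \eqref{system} at $u$; its coefficients are of class $C^{s-m}$. Let $L_0$ be its principal part frozen at $0$. By \eqref{prolong}, the system $(X^IL_0)_{|I|=s-m}$ is Rockland. For $v$ supported in $B_r$, $r\leq1$, the Poincar\'e inequality gives $\|v\|_{j}\leq Cr\|v\|_{j+1}$. Together with (B), this yields
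\[
\|v\|_s\leq C\|L_0v\|_{s-m}\leq C\|Lv\|_{s-m}+o(1)\|v\|_s\qquad(r\to0).
\]
Fix $r$ so small that the last term can be absorbed. Then $L:\Gamma^s_r\to\Gamma^{s-m}_r$ is injective with closed range. Since these are Hilbert spaces, $L$ has a bounded left inverse $R$.

\smallskip
\textbf{Step 2.} \emph{The function $u\circ\Phi_\tau$ is analytic in $\tau$.}
Let $\Phi_\tau$ be one of the flows of Lemma \ref{flows}. As $\Phi_\tau$ is contact, the pulled back vector fields are horizontal:
\[
X_{j,\tau}:=\Phi_\tau^*X_j=\sum_k b_{jk}(\tau,x)X_k .
\]
The functions $b_{jk}-\delta_{jk}$ have compact support in $B_r$. By Lemma \ref{flows}(2), they depend analytically on $\tau$ in every $C^k$ norm. For small $\tau$ and small $v\in\Gamma_r^s$, define
\[
\mathcal F(\tau,v)=F\bigl(\Phi_\tau(x),(X_\tau^I(u+v))_{|I|\leq m}\bigr).
\]

We claim that $\mathcal F$ is a real analytic map into $\Gamma_r^{s-m}$. Indeed, $\mathcal F=F(g+h)$, where
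\[
g=(x,X^Iu)\in C^{s-m}(\oo{B_r}),\qquad h(\tau,v)=\bigl(\Phi_\tau-\id,\ X^I_\tau(u+v)-X^Iu\bigr).
\]
The map $h$ is analytic, vanishes at $(0,0)$, and has components in $\Gamma_r^{s-m}$. The latter is a Banach algebra and a module over $C^{s-m}$. The Cauchy estimates give $\|(\partial^\nu F)\circ g\|_{C^{s-m}}\leq C^{|\nu|+1}\nu!$, and $F(g)=0$. Hence the series
\[
\mathcal F=\sum_{|\nu|\geq1}\frac{(\partial^\nu F)\circ g}{\nu!}\,h^\nu
\]
converges normally for small $h$, which proves the claim.

The derivative of $R\mathcal F$ in $v$ at $(0,0)$ is the identity. By the analytic implicit function theorem, the equation $R\mathcal F(\tau,v)=0$ has a unique small solution $v(\tau)$, and it is analytic in $\tau$. On the other hand, $v_\tau=u\circ\Phi_\tau-u$ lies in $\Gamma^s_r$ and tends to $0$ there as $\tau\to 0$. Composing \eqref{system} with $\Phi_\tau$ shows that $\mathcal F(\tau,v_\tau)=0$. Thus $v_\tau=v(\tau)$ for small $\tau$. In particular, $\tau\mapsto u\circ\Phi_\tau$ is analytic with values in $C^0(\oo{B_r})$.

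\smallskip
\textbf{Step 3.} \emph{Conclusion.}
Near $0$, the generator $V$ of $\Phi_\tau$ is real analytic and nonzero. Choose real analytic coordinates $y$ with $V=\partial/\partial y_1$. Step 2 gives $|\partial_{y_1}^ju|\leq C^{j+1}j!$ near $0$ for all $j$. Therefore every covector in the analytic wave front set of $u$ over $0$ annihilates $V(0)$; see \cite[\S\S8.4--8.5]{Ho}. The $2d+1$ generators span $T_0\Hb$, so this wave front set is empty over $0$. Hence $u$ is real analytic near $0$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{moduli}}\label{secmain}

We supplement the equations $N=0$ and $\cI=0$ by the gauge condition
\[
G(\varphi):=D^*\varphi+\bar D^*\bar\varphi=0 .
\]
The three equations have orders $1$, $2n+2$ and $2$. By horizontal differentiation, we obtain a real analytic system of order $m=2n+2$ for the real and imaginary parts of $\varphi$:
\begin{equation}\label{gauged}
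X^IN(\varphi)=0\ \ (|I|=m-1),\qquad \cI(\varphi)=0,\qquad X^IG(\varphi)=0\ \ (|I|=m-2).
\end{equation}

\begin{prop}\label{rockland}
If $n\geq3$, the linearization of \eqref{gauged} at $\varphi=0$ is Rockland.
\end{prop}

\begin{proof}
The linearization is left invariant and homogeneous of order $m$. Complexify it, replacing $\bar\varphi$ by an independent symmetric matrix $\sigma$. Let $(\varphi,\sigma)$ lie in its kernel in a nontrivial irreducible representation. By \eqref{prolong},
\begin{equation}\label{closed}
Z_{\bar\alpha}\varphi_{\beta\gamma}=Z_{\bar\beta}\varphi_{\alpha\gamma},\qquad Z_\alpha\sigma_{\beta\gamma}=Z_\beta\sigma_{\alpha\gamma},\qquad D^*\varphi+\bar D^*\sigma=0 ,
\end{equation}
and also $\cI'(\varphi,\sigma)=0$. Lemma \ref{linear} is an identity between left invariant operators. Hence, in every representation,
\begin{equation}\label{Pfg}
\cI'(Df,\bar Dg)=\frac c{2i}P(f-g).
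\end{equation}

In a character, the first two equations in \eqref{closed} give $\varphi=Df$ and $\sigma=\bar Dg$ for scalars $f,g$. By \eqref{Pfg} we get $f=g$, and then the last equation in \eqref{closed} gives $f=0$.

Now consider $\pi_\lambda$ with $\lambda>0$. The case $\lambda<0$ follows by conjugation. The first equation says that $\partial_{x_\alpha}\varphi_{\beta\gamma}$ is totally symmetric. So $\varphi=Df$ for a power series $f=\sum f_l$, and we may take $f_0=f_1=0$. The second equation says that $x_\alpha\sigma_{\beta\gamma}=x_\beta\sigma_{\alpha\gamma}$. Since $d\geq2$, unique factorization gives $\sigma_{\beta\gamma}=x_\beta\eta_\gamma$ for some power series $\eta_\gamma$. The symmetry of $\sigma$ then gives $\sigma=\bar Dg$ for a power series $g$. From $Af=D^*\varphi$, $\bar Ag=\bar D^*\sigma$ and \eqref{eigen}, we see that $f$ and $g$ are smooth vectors.

The remaining equations now read
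\[
P(f-g)=0,\qquad Af+\bar Ag=0 .
\]
For $l\geq2$, the eigenvalue of $P$ in \eqref{eigen} is nonzero, so $f_l=g_l$. As $A+\bar A>0$, both vanish. For $l\leq1$ we have $f_l=0$, and $\bar A>0$ gives $g_l=0$. Thus $\varphi=\sigma=0$.
\end{proof}

Let $Y$ be the compact quotient of $\Hb$ by a lattice acting on the left, chosen so that $B_2$ embeds in $Y$. All our operators descend to $Y$.

\begin{prop}\label{gauge}
Let $s$ be large. If $\varphi$ is a deformation tensor on $Y$ which is sufficiently small in $C^{s+3}$, then there is $\Psi\in\mathcal D^{s+1}$ with $G(\Psi^*\varphi)=0$. Moreover, $\Psi\to\id$ in $\mathcal D^{s+1}$ and $\Psi^*\varphi\to0$ in $\Gamma^s$ as $\varphi\to0$.
\end{prop}

\begin{proof}
By (A) and (C), the map $(\Psi,\varphi)\mapsto\Psi^*\varphi\in\Gamma^s$ is of class $C^1$ near $(\id,0)$ in $\mathcal D^{s+1}\times C^{s+3}$. Hence $(\Psi,\varphi)\mapsto G(\Psi^*\varphi)$ is a $C^1$ map into the space of real functions in $\Gamma^{s-2}$ with mean zero. Its derivative in $\Psi$ at $(\id,0)$ sends a real Hamiltonian $f\in\Gamma^{s+2}$ to
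\[
G(Df)=(A+\bar A)f .
\]
By \eqref{eigen} and the formula following it, $A+\bar A$ is uniformly comparable to $\cL^2$ on the nontrivial irreducible summands of $L^2(Y)$. The trivial summand consists of the constants. So the derivative is surjective, with the constants as its kernel, and the implicit function theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
\textbf{Case 1.} $n\geq3$.
Let $p\in\Sigma$. By Darboux's theorem, a neighborhood of $p$ is described by a smooth integrable deformation tensor $\varphi$ near $0\in\Hb$. After a linear symplectic change of the variable $z$, we may assume $\varphi(0)=0$. Then $\varphi\circ\delta_r\to0$ in $C^\infty(B_2)$ as $r\to0$.

Take $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and regard $\tilde\varphi=\chi\cdot(\varphi\circ\delta_r)$ as a deformation tensor on $Y$. On $B_1$, it defines a CR structure equivalent to a neighborhood of $p$. Fix a large $s$. For small $r$, Proposition \ref{gauge} gives $\Psi$ such that $\varphi'=\Psi^*\tilde\varphi$ is small in $\Gamma^s$ and satisfies $G(\varphi')=0$. By (A), $\Psi$ and $\varphi'$ are of class $C^k$, with $k$ as large as we wish.

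Near $x_0=\Psi^{-1}(0)$, the structure $\varphi'$ is integrable. It also satisfies $\cI(\varphi')=0$ there, because $\cI$ is natural under diffeomorphisms and its vanishing is independent of the contact form. Thus $\varphi'$ solves \eqref{gauged} near $x_0$.

The $m$-jet of $\varphi'$ at $x_0$ is small. By Proposition \ref{rockland} and the openness in (B), the principal part of the linearization at $\varphi'$ is Rockland at $x_0$. By Theorem \ref{hypo}, $\varphi'$ is real analytic near $x_0$. A real analytic CR structure is locally that of a real analytic hypersurface \cite{AF}, and $\Psi$ is smooth near $x_0$ by (D). So $\Sigma$ is analytic near $p$.

\smallskip
\textbf{Case 2.} $n=2$.
Here $\psi_0$ is a nonzero multiple of $\cO$, so $\Sigma$ is obstruction flat. Given $p\in\Sigma$, choose local coordinates and a smoothly bounded strongly pseudoconvex domain in $\C^2$ whose boundary agrees with $\Sigma$ near $p$. By \cite{LM,Gr1}, its Cheng--Yau solution $u$ is a smooth defining function near $p$. Near $(p,0)$, consider
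\begin{equation}\label{inflate}
\tilde\Sigma=\{(z,w):\ |w|^2=u(z)\},\qquad w\in\C .
\end{equation}
This is a smooth strongly pseudoconvex hypersurface in $\C^{3}$. Taking the Schur complement of the entry $\partial_w\partial_{\bar w}(u-|w|^2)=-1$ in \eqref{MA}, we find
\[
J(u-|w|^2)=J(u)=1\quad\text{on }\{|w|^2<u\}.
\]
Hence $\tilde\Sigma$ is obstruction flat, and it is analytic by Case 1.

By (D), the CR involution $\iota(z,w)=(z,-w)$ is real analytic for the analytic structure of $\tilde\Sigma$. Its fixed set $\Sigma\times\{0\}$ is therefore a real analytic submanifold. The bundle $T^{1,0}\Sigma$ is the $+1$ eigenspace of $d\iota$ on $T^{1,0}\tilde\Sigma$ along this submanifold, so it too is real analytic. Thus $\Sigma$ is analytic near $p$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{moduli}$]
By Theorem \ref{main}, we may take $\mathsf J$ and a contact form to be real analytic. Describe nearby structures by deformation tensors $\varphi$ relative to $\mathsf J$, and define $N(\varphi)$ and $\cI(\varphi)$ as before. Let $Df$ be the velocity of $\mathsf J$ under the contact flow with Hamiltonian $f$, extended complex linearly in $f$, and let $G=D^*\varphi+\bar D^*\bar\varphi$.

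At any point we can choose a Darboux chart in which $\mathsf J$ agrees with the flat structure at that point. The frozen principal parts of $D$, $G$ and the linearizations of $N$ and $\cI$ are then those computed above.

On real functions, $GD=A+\bar A$ is thus a self-adjoint Rockland operator. Its kernel is $\mathfrak k=\{f\text{ real}:Df=0\}$, so its range is $\mathfrak k^\perp$, and $G$ takes its values in $\mathfrak k^\perp$. The proof of Proposition \ref{gauge} now shows that every structure $C^{s+3}$-close to $\mathsf J$ is equivalent to one with $G(\varphi)=0$ and $\varphi$ small in $\Gamma^s$.

It remains to describe the zeros near $0$ of the real analytic map
\[
(N,\cI,G):\ \Gamma^s\longrightarrow\Gamma^{s-1}\oplus\Gamma^{s-2n-2}\oplus\Gamma^{s-2}.
\]
By Proposition \ref{rockland} and (B), its derivative at $0$ has closed range and a finite dimensional kernel $E$. Project the equation onto this range and apply the implicit function theorem. We obtain an analytic map $y\mapsto\varphi_y$, defined on a ball in $E$, whose image contains all small zeros. The remaining equations cut out a real analytic subset $S$ of the ball.

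For $y\in S$, the tensor $\varphi_y$ is real analytic on $\Sigma$ by Theorem \ref{hypo}, and it defines a CR structure $\mathsf J_y$ with $\cI=0$. The equivalences found above are smooth by (D).
\end{proof}

\section{Proofs of the corollaries}\label{seccor}

\begin{proof}[Proof of Corollary $\ref{domains}$]
By Theorem \ref{main} and \cite{AF}, $\partial\Omega$ embeds as a real analytic hypersurface in a complex manifold $X_0$. By Lewy's extension theorem, the coordinate functions of $\C^n$ extend holomorphically to the pseudoconvex side in $X_0$. They identify a one-sided collar in $X_0$ with a collar of $\partial\Omega$ in $\oo\Omega$. Gluing along this collar gives a complex manifold $X\supset\oo\Omega$ in which $\partial\Omega$ is real analytic.

The function $|z|^2$ extends to a strictly plurisubharmonic function near $\oo\Omega$, so $\oo\Omega$ has a Stein neighborhood in $X$. The inclusion $\oo\Omega\to\C^n$ is therefore a $C^1$ limit of maps holomorphic near $\oo\Omega$ in $X$; see \cite{FFW}. A sufficiently close approximation is an embedding, and we let $\Omega'$ be the image of $\Omega$. The hypotheses and the conclusion of both conjectures are invariant under biholomorphisms that are smooth up to the boundary. This proves the last assertion of the corollary.

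Now suppose $\cO\equiv0$. Let $u\in C^\infty(\oo{\Omega'})$ be the Cheng--Yau solution, and let $p\in\partial\Omega'$. As in Case 2 above, the hypersurface $\tilde\Sigma\subset\C^{n+1}$ given by \eqref{inflate} is obstruction flat near $(p,0)$, and hence analytic. The rotations of $w$ act real analytically on it, by (D). Averaging over this action, we find analytic CR coordinates $(z',w')$ near $(p,0)$ such that $z'$ is invariant and $w'$ has weight one.

In these coordinates, $\tilde\Sigma$ is a rotation invariant, real analytic, strongly pseudoconvex hypersurface. So it has the form $|w'|^2=u_1(z')$ with $u_1$ real analytic. By equivariance, $z'=F(z)$ and $w'=h(z)w$, where $F$ and $h$ are holomorphic in $\Omega'$ and smooth up to the boundary near $p$. Also $\det F'(p)\neq0$ and $h(p)\neq0$. Thus
\[
u_1\circ F=|h|^2u .
\]
The map $F$ restricts to a CR diffeomorphism between the real analytic hypersurfaces $\partial\Omega'$ and $\{u_1=0\}$. By (D), it extends holomorphically across $p$. Applying $J$ to the last identity gives
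\[
\bigl(J(u_1)\circ F\bigr)\,|\det F'|^2=|h|^{2(n+1)} .
\]
Hence $|h|^2$ extends real analytically across $p$, and so does $u=(u_1\circ F)/|h|^2$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{continuation}$]
By Theorem \ref{main}, the Chern--Moser tensor (the Cartan tensor if $n=2$) is real analytic. It vanishes exactly on the open sets where $\Sigma$ is spherical \cite{CM}. This proves (1).

For (2), note that $\partial\Omega$ is analytic and simply connected. The local infinitesimal automorphism therefore extends to all of $\partial\Omega$ \cite{Am}. By \cite{CE1}, a compact obstruction flat CR three-manifold with a nontrivial infinitesimal automorphism is spherical. Being simply connected, $\partial\Omega$ is then CR diffeomorphic to the sphere \cite{BuS}. By Hartogs' extension theorem, this diffeomorphism and its inverse extend to biholomorphisms between $\Omega$ and the ball.
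\end{proof}

\end{document}
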